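\documentclass[11pt]{article}
\usepackage{latexsym,amssymb,amsmath,amsfonts}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\mean}{\operatorname{mean}}
\newtheorem{theorem}{\bf Theorem}[section]
\newtheorem{corollary}[theorem]{\bf Corollary}
\newtheorem{lemma}[theorem]{\bf Lemma}
\newtheorem{proposition}[theorem]{\bf Proposition}
\newtheorem{example}[theorem]{\bf Example}

\begin{document}

\title{\sc Ergodicity of the frame flow on $1/4$-pinched manifolds of finite volume}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\centerline{\small\bf Abstract}
We consider complete manifolds of finite volume and pinched negative curvature, whose curvature tensor has bounded derivatives. When the curvature is pointwise $1/4$-pinched, we prove that the frame flow is ergodic, unless the manifold is complex, quaternionic or Cayley hyperbolic. In particular, every closed, strictly $1/4$-pinched, negatively curved manifold has ergodic frame flow. This proves a conjecture of Brin in all dimensions.

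\section{Introduction}

Let $X$ be a Hadamard manifold of dimension $n\ge 3$ with curvature $-b^2\le K_X\le -a^2<0$. Let $\Gamma$ be a torsion-free, orientation-preserving lattice of $X$, and $\bar X=\Gamma\backslash X$. When $\bar X$ is compact, its geodesic flow is ergodic for the Liouville and the Bowen-Margulis measures, whatever the pinching. For nonuniform lattices the pinching matters. F.~Dal'Bo, M.~Peign\'e, J.C.~Picaud and A.~Sambusetti \cite{DPPS} proved that the Bowen-Margulis measure is finite and ergodic if $b\le 2a$, and that both properties can fail beyond this threshold.

The same threshold has long been expected to govern the {\em frame flow}, even for compact $\bar X$. This flow moves a positive orthonormal frame by parallel transport along the geodesic tangent to its first vector. It cannot be ergodic on a K\"ahler manifold, and complex hyperbolic manifolds are exactly $\frac14$-pinched. In 1982, M.~Brin \cite{Br2} conjectured that {\em the frame flow of a closed, strictly $\frac14$-pinched, negatively curved manifold is ergodic.}

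Brin and Gromov \cite{BG} proved ergodicity, without pinching, for odd $n\neq7$. The other dimensions were treated by Brin-Karcher \cite{BK} and Burns-Pollicott \cite{BP} for pinching constants close to $1$. The best constants known to us are due to M.~Ceki\'c, T.~Lefeuvre, A.~Moroianu and U.~Semmelmann \cite{CLMS}. They are about $0.3$ when $n=4$ or $n\equiv2 \bmod 4$ and about $0.6$ for the other even $n$, with the special values $0.49\ldots$, $0.62\ldots$, $0.57\ldots$ for $n=7,8,134$.

We will prove the conjecture, including the limit case and allowing cusps. We say that $X$ has {\em bounded geometry} if each covariant derivative of its curvature tensor is bounded; this is automatic when $\bar X$ is compact. Let $\kappa(x)$ be the minimum of $-K_X$ over the planes at $x$. We say that $X$ is {\em pointwise $\delta$-pinched} if $-K_X\le\kappa(x)/\delta$ at every $x$.

Call {\em admissible} a finite, flow-invariant measure of full support on the unit tangent bundle $U\bar X$, whose lift is equivalent to a product $\nu^-\otimes\nu^+\otimes dt$ in Hopf's coordinates. The Liouville measure is admissible in bounded geometry, and so is the Bowen-Margulis measure when it is finite (cp. \cite{PPS}). We lift measures to the frame bundle by the Haar measure of the fibres.

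\begin{theorem}\label{main}
Let $X$ be a pointwise $\frac14$-pinched Hadamard manifold of bounded geometry, with $K_X\le-a^2<0$, and let $\Gamma$ be a lattice of $X$, uniform or not. Then exactly one of the following holds:

\noindent (i) the frame flow of $\bar X$ is ergodic for the lift of every admissible measure;

\noindent (ii) $X$ is a symmetric space of nonconstant curvature, that is, up to scale, a complex, quaternionic or Cayley hyperbolic space.
\end{theorem}

\noindent The spaces in (ii) are not strictly $\frac14$-pinched at any point, so we obtain:

\begin{corollary}[Brin's conjecture]
The frame flow of a closed, oriented, strictly $\frac14$-pinched, negatively curved manifold is ergodic for the volume.
\end{corollary}

\noindent If $b\le2a$, the finiteness theorem of \cite{DPPS} shows that (i) also applies to the Bowen-Margulis measure of a nonuniform lattice.

Brin further conjectured that reduced holonomy is the only obstruction to ergodicity, for any pinching. We do not settle this, but in half of the even dimensions we can go below $\frac14$:

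\begin{theorem}\label{kahler}
Let $n=4$ or $n\equiv2\bmod4$, and let $X,\Gamma$ be as in Theorem \ref{main}, except that $X$ is only pointwise $\delta$-pinched for some $\delta>\frac2{11}$. Then either (i) holds or $X$ is K\"ahler.
\end{theorem}

Our starting point is the strategy of \cite{CLMS}, recalled in \S\ref{group}. If the frame flow is not ergodic, there is a tensor $u(v)$ which is parallel along geodesics and polynomial in the velocity $v$. The topology of spheres leaves few possibilities for it.

In \cite{CLMS} the degree of $u$ is bounded through the Pestov identity. We bound it instead by a maximum principle on the complex null cone (Degree Estimate, \S\ref{cone}), in the spirit of the vanishing theorems for negative holomorphic bundles \cite{Ko}. An invariant subbundle then turns out to be quadratic in $v$. In \S\ref{reducible} we extend to such subbundles Berger's argument \cite{Be2} on the pinching of K\"ahler manifolds. In dimensions $7$ and $8$ some spinorial structures remain. For these, in \S\ref{spinors}, we combine the Pestov and Lichnerowicz formulas so that only sectional curvatures appear; the general idea of combining several Weitzenb\"ock formulas is well known, see \cite{SW}. The proofs are completed in \S\ref{end}.

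\vspace{2mm}
{\footnotesize
\noindent{\sc Notations.} We set $R(e,f)=[\nabla_e,\nabla_f]-\nabla_{[e,f]}$ and $R(e,f,g,h)=\la R(e,f)g,h\ra$. Thus, for orthonormal $e,f$, the number $k(e,f)=R(e,f,e,f)=-K_X(e,f)$ is {\em positive}. In a frame we write $R_{ijkl}$ and $k_{ij}$. The Jacobi operator $R_vY=R(v,Y)v$ is positive on $v^\perp$. We denote by $N\to UX$ the bundle with fibre $v^\perp$. For a tensor $u$ depending on $v\in TX$, we write $\nabla_Yu$ and $\partial_Yu$ for its horizontal and vertical derivatives, and $Gu=\nabla_vu$ for its derivative along the geodesic flow. The {\em null cone} is the set of $z\in T_xX\otimes\C$ with $\sum z_i^2=0$.\par}

\section{The transitivity group and its invariants}\label{group}

{\em From now on, $X$ has dimension $n\ge3$, bounded geometry and $K_X\le-a^2<0$.}

\vspace{1mm}
Apart from the treatment of dimension $134$, this section adapts known facts to the noncompact setting.

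If $v,v'\in UX$ lie on the same strong stable leaf, their geodesics approach each other exponentially fast. Transporting along the first one to infinity and back along the second defines an isometry $N_v\to N_{v'}$, the {\em stable holonomy}. The unstable holonomy is defined likewise. Fix $v_0\in UX$. Brin's {\em transitivity group} $H\subset SO(N_{v_0})=SO(n-1)$ is the closure of the group of holonomies of the loops in $UX$ made of stable, unstable and orbit segments \cite{Br1}.

Let $V$ be a tensor or spinor bundle of $X$. A section of its pull-back to $UX$ is called {\em invariant} if it is smooth, has bounded derivatives of every order, and satisfies $Gu=0$. Then $u(-v)$ is invariant too, and so are the even and odd parts of $u$.

\begin{proposition}\label{brin}
The group $H$ is connected, and the structure group of $TS^{n-1}$ reduces to $H$. For a tensor bundle, evaluation at $v_0$ identifies the invariant sections with the tensors fixed by $H$. In particular, invariant functions are constant.
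\end{proposition}

\noindent{\bf Proof.} Take the closure of the set of frames obtained from a given frame over $v_0$ by holonomies and the flow. By the local product structure, it is a continuous principal $H$-bundle over $UX$. Its connected components are preserved by the holonomies and the flow, so it is connected. As $UX$ is simply connected, $H$ is connected. Restricting to a fibre of $UX$ gives the reduction of $TS^{n-1}$.

An invariant section is uniformly continuous, hence preserved by the holonomies. Conversely, a tensor fixed by $H$ spreads to a continuous section preserved by the flow and the holonomies. By bounded geometry, the stable and unstable leaves are uniformly smooth, and the flow contracts them exponentially in every $C^r$ norm, in the appropriate time direction. So the section has uniformly bounded derivatives along the weak stable and strong unstable leaves. By Journ\'e's lemma \cite{Jo}, a function with this property along two transverse foliations is smooth. The estimates in that lemma are local, and depend only on the leafwise bounds and on the transversality. They are therefore uniform on $UX$.$\Box$

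\begin{proposition}[Ergodicity Criterion]\label{hopf}
If $H=SO(n-1)$, the frame flow of $\bar X$ is ergodic for the lift of every admissible measure.
\end{proposition}

\noindent{\bf Proof.} This is Hopf's argument. By the Peter-Weyl theorem, it is enough to consider a flow-invariant $L^2$ section $u$ of the bundle associated with an irreducible representation of $SO(n-1)$. Such a section is an $L^2$-limit of Birkhoff averages of compactly supported continuous sections. So it is preserved by both holonomies on a set of full measure.

In a product box, spread a typical value of $u$ along its unstable leaf, and then along the weak stable leaves. By Fubini's theorem, the resulting continuous section equals $u$ almost everywhere. The same holds with the two foliations exchanged. Since the measure has full support, all these sections agree, so $u$ has a continuous version preserved by all holonomies. Its value at $v_0$ is fixed by $H$. Hence $u=0$, or the representation is trivial and $u$ is constant.$\Box$

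\begin{proposition}\label{top}
If $H\ne SO(n-1)$, then one of the following holds:

\noindent (a) $n$ is even and $H$ acts reducibly on $\R^{n-1}$;

\noindent (b) $H$ acts irreducibly, and either $n=7$, $H\subset U(3)$, or $n=8$, $H\subset G_2$.
\end{proposition}

\noindent{\bf Proof.} The proper connected subgroups to which $TS^{n-1}$ may reduce are described in \cite{BG} for odd $n$, and in \cite[\S3]{CLMS} for even $n$, following \cite{Le,CC}. They satisfy (a) or (b), with one more possibility: $n=134$ and $H$ lies in the adjoint group of $E_7$.

We exclude this one by a variant of a connectivity argument of \cite{CC}. Let $\phi$ be an orthonormal pair in a Cartan subalgebra of $\mathfrak e_7=\R^{133}$. Its orbit has dimension at most $126$, while the Stiefel manifold $V_2(\R^{133})$ is $130$-connected. So the inclusion of the orbit is null-homotopic. If $c:S^{132}\to H$ is a clutching map of $TS^{133}$, then $y\mapsto c(y)\phi$ is null-homotopic, and $S^{133}$ has two independent vector fields. But spheres of dimension $4l+1$ have only one \cite{Ad}.$\Box$

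\vspace{2mm}
The next statement is due to \cite{GPSU} in the compact case.

\begin{proposition}\label{finite}
An invariant section is a finite sum of spherical harmonics in $v$.
\end{proposition}

\noindent{\bf Proof.} We use the Carleman estimate of Paternain and Salo \cite{PS}. If $K_X\le-a^2$, there is $C=C(n,a)$ such that, for all $\tau,m\ge1$ and every smooth, compactly supported $f$ on $UX$ with harmonic components $f_l$,
$$\sum_{l\ge m}l^{2\tau}\|f_l\|_{L^2}^2\le\frac C\tau\sum_{l\ge m+1}l^{2\tau}\|(Gf)_l\|_{L^2}^2 .$$
Trivialize the bundle by radial transport from a point $o$. The connection form is bounded, because Jacobi fields vanishing at $o$ grow exponentially. Let $u$ be invariant, and put $f=\exp(-c\sqrt{1+d(o,\cdot)^2})\,u$. For large $c$, the function $f$ and all its vertical derivatives are in $L^2$. Moreover $Gf=L(v)f$, with $L$ bounded and linear in $v$. Using cut-off functions on $X$, the estimate applies to $f$.

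Since $\|(Gf)_l\|\le C'(\|f_{l-1}\|+\|f_{l+1}\|)$, for $m\ge\tau$ the right-hand side is at most $C''/\tau$ times the left-hand side, with $C''$ independent of $\tau$. Taking $\tau>C''$ gives $f_l=0$ for $l\ge m$.$\Box$

\section{Degree estimates on the null cone}\label{cone}

Assume that $X$ is pointwise $\delta$-pinched, and set $\beta=\frac23(\frac1\delta-1)$. Thus $\beta=2$ when $\delta=\frac14$. We need Berger's inequality together with its equality case.

\begin{lemma}\label{berger}
For orthonormal $e_1,\dots,e_4$ we have $|R_{1234}|\le\beta\kappa$. If $\delta=\frac14$ and $R_{1234}=2\kappa$, then $k(e,f)=5\kappa-k_{12}$ for all unit vectors $e\in{\rm span}(e_1,e_2)$ and $f\in{\rm span}(e_3,e_4)$.
\end{lemma}

\noindent{\bf Proof.} Write $(c,s)=(\cos\theta,\sin\theta)$ and $(c',s')=(\cos\varphi,\sin\varphi)$. The average of $k(ce_1+se_3,c'e_2+s'e_4)$ and of its value at $(-\theta,-\varphi)$ is
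$$g(\theta,\varphi)=c^2c'^2k_{12}+s^2s'^2k_{34}+c^2s'^2k_{14}+s^2c'^2k_{23}+2csc's'(R_{1234}-R_{1423}).$$
Hence $R_{1234}-R_{1423}=g(\frac\pi4,\frac\pi4)-g(\frac\pi4,-\frac\pi4)\le(\frac1\delta-1)\kappa$. Replacing $(e_3,e_4)$ by $(e_4,-e_3)$ gives the same bound for $R_{1234}-R_{1342}$. By Bianchi's identity these two quantities add up to $3R_{1234}$, which proves the inequality.

In the equality case, $g(\frac\pi4,\frac\pi4)=4\kappa$ and $g(\frac\pi4,-\frac\pi4)=\kappa$. So $k_{12}+k_{34}+k_{14}+k_{23}=10\kappa$. As $g$ is maximal at $(\frac\pi4,\frac\pi4)$, its partial derivatives vanish there, which gives $k_{12}=k_{34}$ and $k_{14}=k_{23}$. Thus $k_{14}=5\kappa-k_{12}$. Finally, we may rotate the two pairs without changing $R_{1234}$.$\Box$

\vspace{2mm}
Let $V$ be a unitary representation of $Spin(n)$. A {\em symbol of degree $m$} is a field $\eta$ of homogeneous polynomials of degree $m$ on the null cones, with values in the associated bundle, which is not identically zero, is bounded with all its derivatives, and satisfies
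$$(\nabla_z\eta)(z)=0\qquad\mbox{for every null vector } z.$$
A harmonic polynomial is determined by its restriction to the null cone. So the top harmonic of a nonzero invariant section is a symbol.

Given a frame $(e_1,\dots,e_n)$, put $z=e_1+ie_2$. Let $R^\perp\in\mathfrak{so}(n-2)$ be the compression of $R(e_1,e_2)$ to $\{e_1,e_2\}^\perp$. By Lemma \ref{berger}, its operator norm is at most $\beta\kappa$. Decompose $V=\bigoplus V_p$ into weight spaces for the rotations of the plane $(e_1,e_2)$, normalized so that $z$ has weight $1$. Let $r_p$ be the largest norm with which an element of $\mathfrak{so}(n-2)$ of operator norm $1$ acts on $V_p$.

Finally, let $p$ be the {\em lowest} weight for which the $V_p$-component $U$ of $\eta(z)$ is not identically zero. We regard $U$ as a function on the bundle of (spin) frames.

\begin{proposition}[Degree Estimate]\label{degree}
We have $m-p\le\beta r_p$.

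If $m-p=\beta r_p>0$ then, after replacing $(X,\eta)$ by a pointed smooth limit, there is a frame with $U\ne0$ and the following property. When it is transported along any geodesic tangent to its plane $(e_1,e_2)$, the function $U$ stays constant, and at all times
\begin{equation}\label{eqcase}
k_{12}=\kappa,\qquad iR^\perp U=\beta r_p\kappa\,U .
\end{equation}
\end{proposition}

\noindent{\bf Proof.} Take a sequence of frames along which $|U|$ tends to its supremum, and use the corresponding exponential charts. By bounded geometry, a subsequence of the metrics and of the fields $\eta$ converges smoothly on compact sets. The limit satisfies the same hypotheses, with the same $p$. Any other field with bounded derivatives can be carried to this limit. So we may assume that $|U|$ attains its maximum.

Let $h_1,h_2$ be the horizontal vector fields given by $e_1,e_2$. The equation of a symbol gives $(h_1+ih_2)U=0$, whence
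$$(h_1^2+h_2^2)U=-i[h_1,h_2]U=-iD_{R(e_1,e_2)}U .$$
Here $D_AU$ is the $V_p$-component of $A\cdot\eta(z)-d\eta_z(Az)$, for $A\in\mathfrak{so}(n,\C)$. The operator $D_A$ is differentiation along a complex vertical vector field.

Write $R(e_1,e_2)=A_0+R^\perp+A_++\bar A_+$. Here $A_0$ is the rotation of the plane with $A_0z=-ik_{12}z$, and $A_+=z\wedge Y$ for some complex vector $Y\perp e_1,e_2$. Then
$$D_{A_0}U=i(m-p)k_{12}U,\qquad D_{R^\perp}U=R^\perp U.$$
The element $A_+$ kills $z$ and raises weights, so $D_{A_+}U=0$ by the choice of $p$. Consequently $\la D_{\bar A_+}U,U\ra=D_{\bar A_+}|U|^2$. We obtain, for a smooth real vector field $\xi$,
\begin{equation}\label{bochner}
\Big(\tfrac12(h_1^2+h_2^2)+\xi\Big)|U|^2=|h_1U|^2+|h_2U|^2+(m-p)k_{12}|U|^2-\la iR^\perp U,U\ra .
\end{equation}
At a maximum the left-hand side is nonpositive. Since $k_{12}\ge\kappa$ and $\la iR^\perp U,U\ra\le\beta r_p\kappa|U|^2$, the estimate follows.

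In the equality case, the right-hand side of (\ref{bochner}) is nonnegative everywhere. By Bony's maximum principle \cite{Bo}, the set where $|U|$ is maximal is invariant under the flows of the fields $\cos\theta\,h_1+\sin\theta\,h_2$. On that set the right-hand side vanishes. This gives $h_1U=h_2U=0$ and (\ref{eqcase}).$\Box$

\section{Rigidity of invariant subbundles}\label{reducible}

In this section we treat case (a) of Proposition \ref{top}. No lattice is needed.

\begin{theorem}\label{sym}
If $X$ is pointwise $\frac14$-pinched, $n$ is even and $H$ is reducible, then $X$ is a symmetric space of nonconstant curvature.
\end{theorem}

By Proposition \ref{brin}, $N$ has an invariant symmetric endomorphism which is not scalar. We may take it even. Indeed, if all the even ones were scalar, there would be a nonzero odd one with scalar square. Its trace would be odd and constant, hence zero, which is impossible as $n-1$ is odd.

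The eigenvalues of this endomorphism are constant. Taking a spectral projector or its complement, we get an {\em even, invariant orthogonal projector} $P$ onto a subbundle of $N$ of rank $r$, with $1\le r<n/2$. By Proposition \ref{finite}, $P(v)$ is a homogeneous polynomial in $v$. We take its degree $m$ minimal; it is even, and $P(v)v=0$. We regard $P(v)$ both as an endomorphism and as a bilinear form.

Differentiating $GP=0$ vertically gives $G\partial_YP=-\nabla_YP$. Differentiating it horizontally and using the Ricci identity gives $G\nabla_YP=R(v,Y)\cdot P-\partial_{R_vY}P$. So, for a parallel field $Y\perp v$ along a geodesic,
\begin{equation}\label{ode}
(\partial_YP)''=\partial_{R_vY}P-R(v,Y)\cdot P ,
\end{equation}
where $(A\cdot P)(e,f)=-P(Ae,f)-P(e,Af)$.

\begin{lemma}\label{two}
The degree $m$ equals $2$.
\end{lemma}

\noindent{\bf Proof.} Since $P(v)v=0$, we have $m\neq0$, and only the weights $p=0,1,2$ can occur in $P(z)$. For these, $r_p=2-p$. The Degree Estimate gives $m\le4-p$. It remains to exclude $m=4$, $p=0$.

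In that case, pass to the limit and take the frame of Proposition \ref{degree}. By (\ref{eqcase}), $U$ lies in the symmetric square of the $2\kappa$-eigenspace of $iR^\perp$. This eigenspace is isotropic. So we may choose $e_3,e_4$ such that $w=e_3+ie_4$ lies in the image of $U$ and $U(\bar w,\bar w)\ne0$.

Transport the frame along the geodesic tangent to $v=e_1$. Since $U$ is constant, $iR^\perp w=2\kappa w$ at all times. The plane $(e_1,e_2)$ has extremal curvature, so $R(e_1,e_2)$ preserves it. Hence $R(e_1,e_2)\bar w=2i\kappa\bar w$ and $R_{1234}=2\kappa$. By Lemma \ref{berger}, the planes spanned by $e\in{\rm span}(e_1,e_2)$ and $f\in{\rm span}(e_3,e_4)$ have the extremal value $k=4\kappa$. Therefore
$$R(e,f)e=4\kappa|e|^2f,\qquad R(e,f)f=-4\kappa|f|^2e .$$
Polarizing the first identity and using Bianchi's identity gives $R(e_1,f)e_2=\frac12R(e_1,e_2)f$. So $A=R(e_1,\bar w)$ satisfies
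$$Ae_1=4\kappa\bar w,\qquad Ae_2=i\kappa\bar w,\qquad A\bar z=5\kappa\bar w,\qquad A\bar w=0 .$$
Along the geodesic, $c=P(\bar w,\bar w)$ is constant. By (\ref{ode}), the bounded function $y=(\partial_{\bar w}P)(\bar z,\bar w)$ satisfies $y''=\kappa(4y+5c)$. As $\kappa\ge a^2$, this forces $4y+5c=0$.

The same applies after rotating $(e_1,e_2)$. This replaces $z$ by $e^{-i\theta}z$ and $v$ by $v_\theta={\rm Re}(e^{-i\theta}z)$. So, at the initial point,
$$(\partial_{\bar w}P)(v_\theta)(\bar z,\bar w)=-\tfrac54\,e^{-i\theta}P(v_\theta)(\bar w,\bar w)\qquad\mbox{for all }\theta .$$
The left-hand side is a trigonometric polynomial of degree at most $3$. On the right, the coefficient of $e^{-5i\theta}$ is $-\frac5{64}U(\bar w,\bar w)\ne0$. This is a contradiction.$\Box$

\vspace{2mm}
For a unit vector $v$, let $E(v)$ be the image of $P(v)$, and $F(v)=(\R v\oplus E(v))^\perp$. For a unit vector $w\in E(v)$, define $B_w:v^\perp\to F(v)$ by letting $B_wY$ be the $F(v)$-component of $(\partial_YP)w$.

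\begin{lemma}\label{algebra}
We have $v\in E(w)$. The map $B_w$ sends $F(w)$ isometrically onto $F(v)$, and vanishes on the orthogonal complement of $F(w)$ in $v^\perp$. Its restriction to $F(v)$ is skew-symmetric. Moreover,
\begin{equation}\label{key}
R(v,Y,w,B_wY)\ge k(v,Y)\qquad\mbox{for every unit vector } Y\in F(w).
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Write $P(v)(e,f)=T(v,v;e,f)$, with $T$ symmetric in each pair. As $P(v)v=0$, the cyclic sum of $T$ over its first three arguments vanishes. Hence, for all $e,f$,
$$T(e,e;f,f)=-2T(e,f;e,f)=T(f,f;e,e).$$
In particular $v\in E(w)$, and $P(Z)v=0$ for $Z\in F(v)$. For such $Z$ we get $\la B_wZ,Z\ra=2T(v,Z;Z,w)=-T(Z,Z;v,w)=0$.

For a unit vector $Y\perp v$, write $P(v+tY)=P_0+tP_1+t^2P_2$, so that $P_1=\partial_YP$ and $P_2=P(Y)$. The square of this endomorphism is $(1+t^2)$ times itself. Comparing coefficients gives $P_0P_1w=0$ and $|P_1w|^2=1-\la P(Y)w,w\ra$. Also $\la P_1w,v\ra=-\la w,Y\ra$. So
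$$|B_wY|^2=1-\la P(w)Y,Y\ra-\la w,Y\ra^2 ,$$
which is the squared norm of the projection of $Y$ to $F(w)$. The spaces $F(w)$ and $F(v)$ have the same dimension, so $B_w$ is onto.

Finally, transport $w$ and a unit vector $Z\in F(v)$ along the geodesic. Then $y=B_w^*Z$ has norm $1$ at all times. By (\ref{ode}), $\la y'',Y\ra=R(v,Y,v,y)-R(v,Y,w,Z)$ for every $Y\perp v$. Since $\la y'',y\ra=-|y'|^2\le0$, we get (\ref{key}).$\Box$

\vspace{2mm}
{\bf Proof of Theorem \ref{sym}.} We determine $R_v$, first on $E(v)$ and then on $F(v)$.

Fix a unit vector $w\in E(v)$. The spaces $F(v)^\perp$ and $F(w)^\perp$ have dimension $r+1$ and both contain $v$ and $w$. So $F(v)\cap F(w)$ has dimension at least $n-2r>0$. Take a unit vector $Y$ in it, and put $Z=B_wY$. Since $B_w$ is a skew-symmetric contraction of $F(v)$ and $|Z|=1$, we have $Z\perp Y$ and $B_wZ=-Y$. In particular $Z\in F(w)$. By Bianchi's identity and (\ref{key}),
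$$R(v,w,Y,Z)=R(v,Y,w,Z)-R(v,Z,w,Y)\ge k(v,Y)+k(v,Z)\ge2\kappa .$$
So we are in the equality case of Lemma \ref{berger}, with $k(v,Y)=\kappa$. It follows that $k(v,w)=4\kappa$. (Under strict pinching this is already a contradiction.) Thus
\begin{equation}\label{four}
R_vP(v)=4\kappa|v|^2P(v)\qquad\mbox{for all }v.
\end{equation}

Now let $w'\in E(v)$ and $Z\in F(v)$. Differentiate (\ref{four}) in the direction $w'$, apply it to $w$ and pair with $Z$:
$$R(w',w,v,Z)+R(v,w,w',Z)=\la(4\kappa-R_v)B_ww',Z\ra .$$
Polarizing $R(v,w)w=-4\kappa|w|^2v$ on $E(v)$ gives $R(v,w,w',Z)=-R(v,w',w,Z)$. With Bianchi's identity, the left-hand side above becomes $-3R(v,w',w,Z)$. As $R_v\le4\kappa$, we deduce that $R(v,w',w,B_ww')\le0$.

Consider the trace on $v^\perp$ of the quadratic form $Y\mapsto R(v,Y,w,B_wY)$. We have just seen that $E(v)$ contributes at most $0$. The space $F(v)$ splits into the kernel of $B_w$ and orthogonal planes with $B_wY=\lambda Z$, $B_wZ=-\lambda Y$, $0<\lambda\le1$. Each plane contributes $\lambda R(v,w,Y,Z)\le2\kappa$. So the trace is at most $\kappa\dim F(v)$.

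By (\ref{key}), the same trace is at least that of $R_v$ on $F(w)$. Hence $R_v=\kappa$ on $F(w)$. This space is then orthogonal to $E(v)$, so it equals $F(v)$. We have shown that
$$R_v=\kappa\,({\rm id}+3P(v))\quad\mbox{on }v^\perp .$$
In particular the Ricci tensor is a multiple of the metric, so $\kappa$ is constant by Schur's lemma. Then $R_v$ is parallel along every geodesic, which is equivalent to $\nabla R=0$.$\Box$

\section{Spinors in dimensions 7 and 8}\label{spinors}

We now treat case (b) of Proposition \ref{top}.

\begin{theorem}\label{seven}
If $X$ is pointwise $\frac14$-pinched and has a lattice $\Gamma$, then case (b) does not occur.
\end{theorem}

Let $S$ be the real spinor bundle, of rank $8$ for $n=7$ and $16$ for $n=8$. Clifford multiplication is skew-symmetric, with $v\cdot v=-|v|^2$. We write $\mean$ for the average over the unit sphere of $T_xX$, and $\|\cdot\|$ for the corresponding $L^2$ norm.

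Let $M_j$ be the space of $S$-valued homogeneous polynomials of degree $j$ killed by the vertical Dirac operator $\sum e_i\partial_i$. Recall \cite{DSS} that the harmonic polynomials of degree $j$ form the orthogonal sum $M_j\oplus vM_{j-1}$. Multiplication by a linear form, and hence $G$, maps $M_j$ to $M_{j+1}\oplus vM_j\oplus|v|^2M_{j-1}$.

\begin{lemma}\label{exist}
In case (b), for some $j\le n-6$, there is a nonzero section $u$ of $M_j$ over $X$, defined up to sign and preserved by $\Gamma$, with the following properties. It is bounded, Lipschitz, and smooth where it does not vanish; and there
\begin{equation}\label{twistor}
Gu=vu_1+|v|^2u_2\qquad\mbox{with }u_1\in M_j,\ u_2\in M_{j-1}.
\end{equation}
\end{lemma}

\noindent{\bf Proof.} Let $n=8$. A half-spin representation restricts to $\R\oplus\R^7$ on $G_2$. As $H$ is irreducible on $\R^7$, the half-spin bundle has a unique invariant orthogonal projector of rank one. Since $UX$ is simply connected, it is of the form $\psi\otimes\psi$ for an invariant spinor $\psi$, which $\Gamma$ preserves up to sign.

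Let $j$ be the largest index such that $\psi$ has a component in $M_j\oplus vM_j$. Replacing $\psi$ by $v\psi$ if necessary, we may assume that its $M_j$-component $u$ is nonzero. The $M_{j+1}$-component of $G\psi=0$ gives (\ref{twistor}). Hence $z\cdot u(z)$ is a symbol of degree $j+1$. Here $p\le\frac12$ and $r_p=\frac32$, so the Degree Estimate gives $j\le2$.

\vspace{1mm}
Let $n=7$. The commutant of $H$ on $\R^6$ is $\C$, so $N$ has exactly two invariant orthogonal complex structures $\pm J$. They induce opposite orientations. Hence $J(-v)=-J(v)$, and $\Gamma$ preserves $J$. The spinors of $S\otimes\C$ killed by all the vectors $Y-iJY$, $Y\perp v$, form a line. Let $\Pi(v)$ be the Hermitian projector onto it. It is invariant, hence polynomial, and $\Pi(-v)=\overline{\Pi(v)}$.

Fix $x$. The ring $\C[v]/(\sum v_i^2-1)$ is factorial, by Klein's theorem on quadrics \cite[Ex.~II.6.5]{Ha}. The degree is additive in this ring, because the null cone is irreducible; so its units are constant. The rank one idempotent $\Pi$ therefore factors as $\psi\otimes\psi'$, with polynomial factors which are unique up to constants. By uniqueness and the two symmetries of $\Pi$, we can normalize them so that
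$$\psi'(v)=\overline{\psi(v)}=\psi(-v).$$
Multiplication by $v$ preserves the line of $\psi$, so $v\psi=\pm i\psi$. The top component of $\psi$ is thus $(1\mp iv)u'$, with $u'\in M_j\otimes\C$ and $\overline{u'}=(-1)^ju'$. Write $u'=i^ju$ with $u$ real. Then $\Pi$ has degree $2j+2$ at $x$, and its top part on the null cone is
$$Q(z)=z\cdot u(z)\otimes z\cdot u(z).$$
Now let $j$ be the largest value taken on $X$, and set $u=0$ where the degree is smaller. Then $Q$ is a symbol with $p\le1$ and $r_p\le2$. The Degree Estimate gives $2j+1\le4$, so $j\le1$.

The quadratic map $u\mapsto Q$ is injective up to sign, and is an immersion away from $0$. So $u$ is smooth where it does not vanish. There, $(\nabla_zQ)(z)=0$ gives $z\cdot(\nabla_zu)(z)=0$, which is equivalent to (\ref{twistor}).

It remains to bound $\nabla u$. Since $u$ is real, the image of $u\mapsto Q$ is a closed cone with no pair of opposite nonzero elements. Along a unit speed geodesic, $Q(\pm t)=Q(0)\pm tQ'(0)+O(t^2)$. If $|Q'(0)|^2/|Q(0)|$ could be arbitrarily large, taking $t=|Q(0)|^{1/2}$ and rescaling would produce such a pair in the limit. Hence $|\nabla Q|^2\le C|Q|$, and by homogeneity $|\nabla u|$ is bounded.$\Box$

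\vspace{2mm}
Let $s>0$ be minus the scalar curvature. For a harmonic polynomial section $w$ of $S$, define the function on $X$
$$A(w)=\mean\Big(\sum_Yk(v,Y)|\partial_Yw|^2\Big)-\frac s8\|w\|^2 ,$$
where $Y$ runs over an orthonormal eigenbasis of $R_v$ on $v^\perp$. Write $Gw=G_+w+|v|^2G_-w$ with $G_\pm w$ harmonic, and let $\mathcal D=\sum e_i\nabla_i$ be the horizontal Dirac operator. The sign $\doteq$ will mean equality up to the divergence of a vector field bilinear in $w$ and $\nabla w$.

\begin{proposition}[Integral Formula]\label{integral}
If $w$ is harmonic of degree $m$, then
$$A(w)\doteq(n+2m)\|G_+w\|^2-(n+2m-4)\|G_-w\|^2+\tfrac12\|\mathcal Dw\|^2-\tfrac32\|\nabla w\|^2 .$$
\end{proposition}

\noindent{\bf Proof.} The curvature acts on $w$ by $\mathcal R(e,f)w=R^S(e,f)w-\partial_{R(e,f)v}w$, where $R^S(e,f)=\frac14\sum R(e,f,e_i,e_l)e_ie_l$. Put
$$I=\mean\sum_i\la R^S(v,e_i)w,\partial_iw\ra .$$
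We use the Fischer product $(\cdot,\cdot)$ on polynomials, for which $v_i$ and $\partial_i$ are adjoint. On harmonic polynomials of degree $m$, it is $c_m=n(n+2)\cdots(n+2m-2)$ times the spherical product. Let $w_0=\sum\partial_i\nabla_iw=(n+2m-2)G_-w$. Commuting the derivatives gives
\begin{align*}
(Gw,Gw)&=(\nabla w,\nabla w)+\sum_{i,l}(\partial_l\nabla_iw,\partial_i\nabla_lw)\\
&\doteq(\nabla w,\nabla w)+(w_0,w_0)+\sum_{i<l}\big(\mathcal R(e_i,e_l)w,(v_l\partial_i-v_i\partial_l)w\big).
\end{align*}
We have $(Gw,Gw)=c_m\big((n+2m)\|G_+w\|^2+2\|G_-w\|^2\big)$ and $(w_0,w_0)=c_m(n+2m-2)\|G_-w\|^2$. Dividing by $c_m$, we get the Pestov identity
$$(n+2m)\|G_+w\|^2-(n+2m-4)\|G_-w\|^2-\|\nabla w\|^2\doteq A(w)+\tfrac s8\|w\|^2-I .$$
On the other hand, the Lichnerowicz formula \cite{LM} reads here $\mathcal D^2=\nabla^*\nabla-\frac s4-2\sum_iR^S(v,e_i)\partial_i$. Hence
$$\|\mathcal Dw\|^2\doteq\|\nabla w\|^2-\tfrac s4\|w\|^2+2I .$$
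Eliminating $I$ gives the formula.$\Box$

\vspace{2mm}
For $u\in M_j$, both $u$ and $vu$ are harmonic. We set
$$\Phi(u)=\lambda A(u)+2\big(A(vu)-A(u)\big),\qquad\lambda=\begin{cases}4/5&\mbox{if }(n,j)=(8,1),\\ 1&\mbox{otherwise.}\end{cases}$$

\begin{lemma}\label{negative}
The section $u$ of Lemma \ref{exist} satisfies $\int_{\bar X}\Phi(u)\le-\int_{\bar X}\|\nabla u\|^2$.
\end{lemma}

\noindent{\bf Proof.} Put $\nu=n+2j$, so that $7\le\nu\le12$. Applying $\sum e_i\partial_i$ to (\ref{twistor}) gives $\mathcal Du=-\nu u_1+2vu_2$. Then
$$\mathcal D(vu)=-v\mathcal Du-2Gu=(\nu-2)vu_1 .$$
Moreover $G_+u=vu_1$ and $G_-u=u_2$, while $G_+(vu)=0$ and $G_-(vu)=-u_1+vu_2$. The Integral Formula yields
\begin{align*}
A(u)&\doteq(\nu+\tfrac12\nu^2)\|u_1\|^2-(\nu-6)\|u_2\|^2-\tfrac32\|\nabla u\|^2,\\
A(vu)-A(u)&\doteq-4(\nu-1)\|u_1\|^2-4\|u_2\|^2 .
\end{align*}
In our range, $\nu+\frac12\nu^2\le8(\nu-1)$. So $\Phi(u)\le-\|\nabla u\|^2+{\rm div}\,W$ where $u\ne0$, for a vector field $W$ on $\bar X$ with $|W|\le C\|u\|$.

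Multiply by a cut-off function of $\|u\|/\epsilon$ and by a cut-off function at infinity with bounded gradient, and integrate. The error terms are bounded by constants times the volume of $\{0<\|u\|<2\epsilon\}$ and the volume outside a large ball. Both tend to $0$.$\Box$

\vspace{2mm}
The opposite inequality is purely algebraic.

\begin{lemma}\label{positive}
Let $n\in\{7,8\}$ and $j\le n-6$. If the curvature is $\frac14$-pinched at $x$ and $0\neq u\in M_j$, then $\Phi(u)\ge0$ at $x$. The inequality is strict unless $(n,j)=(8,1)$.
\end{lemma}

\noindent{\bf Proof.} Normalize so that $\kappa=1$ and $\|u\|=1$. Put $d=n-1$ and $\rho=\mean(|u|^2\,{\rm tr}R_v)$. If $j=0$, then $\Phi(u)=2s/n-s/8>0$. Assume from now on that $j\ge1$.

Set $c_Y=v\cdot Y\cdot\partial_Yu$. Then $|\partial_Yu|=|c_Y|$ and $|\partial_Y(vu)|=|u+c_Y|$, so
\begin{equation}\label{phi}
2A(vu)-A(u)=\mean\sum_Yk(v,Y)\big(|c_Y+2u|^2-2|u|^2\big)-\frac s8 .
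\end{equation}
The equation $\sum e_i\partial_iu=0$ says that $\sum_Yc_Y=ju$. As $u$ is harmonic, $\mean\sum|c_Y|^2=j(j+d-1)$. So the spinors $x_Y=c_Y-\frac jdu$ satisfy
\begin{equation}\label{moments}
\sum_Yx_Y=0,\qquad\mean\sum_Y|x_Y|^2=d\sigma,\qquad\mbox{where }\ \sigma=\frac{j(j+d-1)}d-\frac{j^2}{d^2}.
\end{equation}

Next we compare $s$ with $\rho$. The divergence theorem gives
$$(n+2j)\mean(v_i^2|u|^2)=1+2\mean\la v_iu,\partial_iu\ra=1+\frac{2\|\partial_iu\|^2}{n+2j-2}\ge1 .$$
Apply this in a basis diagonalizing the nonnegative quadratic form ${\rm tr}R_v-d|v|^2$. We get $(n+2j)(\rho-d)\ge s-nd$, that is,
$$\frac s8\le\theta\rho-d\varepsilon,\qquad\theta=\frac{n+2j}8,\quad\varepsilon=\frac j4 .$$
When $(n,j)=(8,1)$ we use the exact value instead. Then $u$ is linear, so $A(u)+\frac s8=\frac18\sum_i{\rm tr}R_{e_i}\,|\partial_iu|^2$ in that basis. The identity above gives $\frac s8+\frac15A(u)=\rho$. In this case we set $\theta=1$ and $\varepsilon=0$.

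In all cases, with $b_1=2+j/d$ and $b_0=b_1^2-2-\theta$, formula (\ref{phi}) gives
\begin{equation}\label{lower}
\Phi(u)\ge\mean\sum_Yk(v,Y)\big(|x_Y|^2+2b_1\la x_Y,u\ra+b_0|u|^2\big)+d\varepsilon .
\end{equation}
Choose $t$ as in the following table, and put
$$g=t\sigma+\varepsilon,\qquad q_k=\sqrt{(k-t)(kb_0+g)}.$$
$$\begin{array}{c|cccccc|c}
(n,j)&\sigma&\varepsilon&b_0&b_1&t&g&q_1+q_4\\ \hline
(7,1)&35/36&1/4&113/72&13/6&-1/2&-17/72&\sqrt2+\sqrt{435}/4\\
(8,2)&108/49&1/2&169/98&16/7&0&1/2&(\sqrt{109}+\sqrt{1450})/7\\
(8,1)&48/49&0&78/49&15/7&-1/2&-24/49&9/7+36/7
\end{array}$$
We have $q_1+q_4>3b_1$ in the first two rows, and equality in the third. So there is a number $\ell$ with $|kb_1-\ell|\le q_k$ for $k=1$ and $k=4$. The quadratic form
$$(k-t)|x|^2+2(kb_1-\ell)\la x,u\ra+(kb_0+g)|u|^2$$
is then nonnegative for $k=1$ and $k=4$, hence for all $k\in[1,4]$. In the first two rows we can choose $\ell$ so that it is positive definite.

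Take $k=k(v,Y)$ and $x=x_Y$, sum over $Y$ and average. By (\ref{moments}), the mean in (\ref{lower}) is at least $d(t\sigma-g)=-d\varepsilon$, strictly so in the first two rows.$\Box$

\vspace{2mm}
{\bf Proof of Theorem \ref{seven}.} Assume (b), and take $u$ as in Lemma \ref{exist}. By Lemmas \ref{negative} and \ref{positive}, we must have $(n,j)=(8,1)$ and $\nabla u=0$. The group $Spin(8)$ fixes no nonzero vector of $M_1$, so the holonomy of $X$ is smaller than $SO(8)$. Since $X$ is negatively curved, it is irreducible and not Ricci flat. By Berger's classification \cite{Be1} it is K\"ahler or quaternion-K\"ahler, the symmetric cases included. The complex or quaternionic line of $v$ then defines a proper invariant subbundle of $N$. This contradicts the irreducibility of $H$.$\Box$

\section{Ergodicity and examples}\label{end}

{\bf Proof of Theorem \ref{main}.} If $H=SO(n-1)$, then (i) holds by the Ergodicity Criterion. Otherwise, by Proposition \ref{top} and Theorem \ref{seven}, $n$ is even and $H$ is reducible. Then (ii) holds by Theorem \ref{sym}. In case (ii), the function $k(e_1,e_2)$ is continuous, nonconstant and invariant under the frame flow, so (i) fails.$\Box$

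\vspace{2mm}
{\bf Proof of Theorem \ref{kahler}.} Assume that $H\ne SO(n-1)$. By Proposition \ref{top}, $H$ preserves a subspace of dimension $r$, with $1\le r\le(n-2)/2$. Then $S^{n-1}$ has $r$ independent vector fields \cite[\S27]{St}, so $r=1$ in the dimensions considered. As $H$ is connected, $N$ has an invariant unit section $J$.

The even part of $J$ has constant norm. If it were nonzero, it would give an even self-map of $S^{n-1}$ homotopic to the identity, whereas even maps have even degree. So $J$ has odd degree $m$. Only the weights $0$ and $1$ occur in $J(z)$, with $r_0=1$ and $r_1=0$. Since $\beta<3$, the Degree Estimate gives $m=1$.

Thus $J$ is an orthogonal almost complex structure with $(\nabla_vJ)v=0$, that is, $X$ is nearly K\"ahler. We conclude as in \cite{CLMS}. By Nagy's theorem \cite{Na}, a complete, simply connected nearly K\"ahler manifold is the product of a K\"ahler manifold and a manifold of positive Ricci curvature. Here the second factor must be trivial.$\Box$

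\begin{example}The equality cases.
{\em On the spaces in (ii), the projector onto the $4\kappa$-eigenspace of $R_v$ is quadratic in $v$ and invariant, as in \S\ref{reducible}. On the quaternionic hyperbolic plane, one half-spin bundle is isomorphic to $TX$ by a parallel isometry $u$. There is no parallel spinor, so $u\in M_1$, and $\Phi(u)=0$ by the Integral Formula. This explains the equality in the last row of the table.}
\end{example}

\begin{example}Manifolds which are not $\frac14$-pinched.
{\em The surfaces of Mostow and Siu \cite{MS} are compact, K\"ahler, negatively curved and not locally symmetric. Their frame flow is not ergodic. So the dichotomy of Theorem \ref{main} does not hold without a pinching assumption.}
\end{example}

\end{document}
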